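# Subpolynomial Approximation for Independent Sets of Segments and Algebraic Shapes

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of selecting as many pairwise disjoint objects as possible from $n$ connected objects in the plane, each described by a constant number of polynomials of constant degree. The problem has a quasi-polynomial-time approximation scheme. In polynomial time, however, the best factor known has been $n^{\varepsilon}$ for fixed $\varepsilon>0$ (Fox and Pach, SODA 2011), even for line segments. We break this barrier.

1. We give a deterministic polynomial-time algorithm with approximation factor $2^{O(\sqrt{\log \alpha}\,\log\log \alpha)}=n^{o(1)}$, where $\alpha\le n$ is the size of a largest independent set.
2. We obtain the same factor for weighted objects.
3. We obtain a polynomial-time $2^{O(\sqrt{\log n}\,\log\log n)}$-approximation for coloring the objects.

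The algorithm has two phases. Either some center has a heavy neighborhood, which can be handled on its own, or the instance has a description short enough for exhaustive search.

## 1 Introduction

This paper is about the following problem: *given a set of objects in the plane, find a largest subset of pairwise disjoint ones.* This is the maximum independent set problem (MaxIS) in the intersection graph of the objects. It is NP-hard already for segments [KN90].

How well it can be approximated depends on the objects. Unweighted pseudo-disks admit a polynomial-time approximation scheme [CH12]. Constant factors are known for axis-parallel rectangles [Mit21, GKM+22, GRR26] and for convex polygons with a bounded number of edge directions [GHMT24].

Much less is known for segments of arbitrary directions. Agarwal and Mustafa [AM06] gave an $n^{1/2+o(1)}$-approximation. Fox and Pach [FP11] improved this to $n^\varepsilon$ for every fixed $\varepsilon>0$, with a running time whose exponent grows as $\varepsilon$ decreases. Quasi-polynomial time suffices for a factor of $1+\varepsilon$ [AHW19]. To our knowledge, it has remained open whether a polynomial-time algorithm can achieve a factor of $n^{o(1)}$. We show that it can.

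### 1.1 Our contributions

Our results hold for compact connected semi-algebraic sets of constant complexity. These include segments, triangles, arbitrarily rotated rectangles, polygons with a bounded number of vertices, ellipses and algebraic arcs of bounded degree.

1. A deterministic polynomial-time $2^{O(\sqrt{\log\alpha}\log\log\alpha)}$-approximation for MaxIS (Theorem 7). The factor depends only on the optimum $\alpha$, and the exponent of the running time depends only on the complexity of the objects.

   In comparison, the algorithms of [AM06, FP11] lose a fixed power of $n$.

2. The same factor for the weighted problem, where $\alpha$ is still the maximum cardinality of an independent set (Theorem 10).

3. A polynomial-time $2^{O(\sqrt{\log n}\log\log n)}$-approximation for partitioning the objects into the fewest independent sets (Corollary 11).

We do not obtain a constant or polylogarithmic factor. Also, the algorithm of [FP11] applies to arbitrary curves with a bounded number of pairwise intersections, whereas ours needs an algebraic description.

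### 1.2 Technical Challenges

The schemes of Adamaszek, Har-Peled and Wiese [AW13, AHW19] cut the plane recursively. A balanced cut made of $t$ pieces destroys roughly a $1/t$ fraction of an optimal solution, and the best sequence of cuts can be found in time $n^{O(t)}$. A subpolynomial factor needs $t\to\infty$. We therefore need to describe each piece of a cut with $O((\log n)/t)$ bits.

**(i) Heavy centers.** Our algorithm resembles the scheme that Bar-Yehuda, Censor-Hillel, Maus, Pai and Pemmaraju [BCM+20] use for vertex cover on the square of a graph. There, a center with many remaining neighbors is handled separately, because its neighborhood is a clique. Once no center is heavy, the remaining graph may be dense, but it has a short description and is solved by brute force.

We round each object outwards to one of about $r=n^{1/t}$ shapes. Our *centers* are the possible pieces of a cut. The *neighborhood* of a center consists of the objects that it meets only after rounding. If no neighborhood holds much of the optimal solution, then rounding is harmless. There are only $r^{O(t)}=n^{O(1)}$ different ways to cut the rounded instance, so we can try them all. Otherwise we recurse into a heavy neighborhood. The role of the clique structure is played by the fact that every neighborhood contains only an $r^{-\Omega(1)}$ fraction of the *input*. This recursive step is crude and loses a factor $t^{O(1)}$, but it can happen only $O(t)$ times along any branch.

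**(ii) Forgetting old cuts.** A subproblem can remember only its own boundary. Hence the objects admitted to a region must also be admitted to every larger region. We ensure this by rounding objects to actual subsets of the plane.

**(iii) Counting recursive calls.** A region takes $\Theta(\log n)$ bits to describe, so we cannot remember one on each of $\Theta(t)$ levels of recursion. We lift the rounded shapes to points in a space of constant dimension. There, the part of a neighborhood inside a region splits into $t^{O(1)}$ sets, each of which has an $O(\log r)$-bit description that does not refer to the region.

### 1.3 Further Related Work

Cheap balanced cuts and the dynamic program over them are due to Adamaszek and Wiese [AW13]. The construction of such cuts from sampling and planar separators appears in [AHW19]. Section 4 is a version of that argument for our objects, and we claim no novelty for it.

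Chuzhoy and Ene [CE16] speed up the dynamic program for axis-parallel rectangles by aligning cuts with coarse grids. Bergé, Bonnet, Déprés and Watrigant [BBDW23] approximate MaxIS on graphs of bounded twin-width by combining recursive solutions through a small quotient graph. Our rounding relies on linearization [AM94] and simplicial partitions [Mat92]. Approximating semi-algebraic ranges from inside by a small family of sets is closely related to the Mnets of Dutta, Ghosh and Mustafa [DGM19].

Recently, Bonnet and Chang [BC26] gave a quasi-polynomial-time scheme for weighted MaxIS on graphs with strongly edge-sublinear separators. Lokshtanov et al. [LPS+26] gave approximation schemes for vertex deletion problems on induced-minor-free graphs.

### 1.4 Outline

- Section 2 defines the problems and states the known results that we use.
- Section 3 shows how to round the objects.
- Section 4 shows how to cut a region.
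- Section 5 presents the algorithm and its consequences.

## 2 Problems & Notation

A subset of the plane has *complexity at most $k$* if membership in it is determined by the signs of at most $k$ real polynomials of degree at most $k$. Such a set is encoded by a real vector $p$ of fixed length, consisting of the coefficients and one flag for each sign pattern. We write $[p]$ for the set encoded by $p$.

We fix $k$ throughout, and all constants may depend on it. An *object* is a nonempty compact connected set of complexity at most $k$. The input consists of the encodings of $n$ objects. We may assume that the encodings are distinct and, after translating and scaling, that all objects lie in the open square $\Omega=(0,1)^2$. Running times count arithmetic operations and comparisons. Logarithms are to base 2.

A set of objects is *independent* if its members are pairwise disjoint, and $\alpha(U)$ is the largest size of an independent subset of $U$. A *$\rho$-approximation* is an independent set whose size, or weight, is at least a $1/\rho$ fraction of the optimum. In approximation factors, $\alpha$ stands for the larger of 4 and the independence number of the input.

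**Trapezoids and centers.** The facts in this paragraph are standard consequences of quantifier elimination and cylindrical decomposition [BPR06]. There is a constant $k_1\ge1$ such that the open $\lambda$-neighborhood of an object has complexity at most $k_1$, for every $\lambda>0$. A *trapezoid* is a nonempty subset of $\Omega$ of the form
$$\{(x,y): a<x<b,\ f(x)<y<g(x)\},$$
where $f<g$ are continuous functions on $(a,b)$ whose graphs lie in zero sets of nonzero polynomials of degree at most $k_1$. Every open subset of $\Omega$ of complexity at most $k_1$ contains $O(1)$ pairwise disjoint trapezoids whose union is dense in it. There is a constant $k_2$ such that all trapezoids and their closures have complexity at most $k_2$. A *center* is any set of complexity at most $k_2$.

**Tools.** A relation between real vectors is *definable* if it is given by a fixed first-order formula over the ordered field of reals. A *cell* in $\mathbb R^d$ is an intersection of at most $2d+2$ open or closed halfspaces. Every relatively open simplex is a cell, and cells are also encoded by vectors of fixed length. A hyperplane *crosses* a cell if it meets the cell without containing it. The dimension $d$ is always a constant.

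**Fact A (Linearization [AM94, BPR06]).** For any fixed finite list of definable relations $R(p,q)$ there is an injective polynomial map $\phi$ into some $\mathbb R^d$, $d\ge2$, with the following property. For every $q$ there are $O(1)$ hyperplanes such that the truth of each $R(p,q)$ depends only on the position of $\phi(p)$ relative to each of them (on it, or on which side).

Indeed, one eliminates quantifiers and lets $\phi(p)$ list all monomials in $p$ up to a sufficiently large constant degree.

**Fact B (Partition theorem [Mat92]).** Given $m$ points in $\mathbb R^d$ and an integer $2\le s<m$, one can compute in deterministic polynomial time a partition of the points into classes with sizes in $[s,2s)$, and a relatively open simplex containing each class, such that every hyperplane crosses $O((m/s)^{1-1/d})$ of the simplices.

**Fact C (Arrangements, see [Mat02]).**

1. Given $m\ge1$ hyperplanes in $\mathbb R^d$, any finite point set can be covered by $O(m^d)$ cells, none of which is crossed by any of the hyperplanes. One may take the relatively open simplices of the bottom-vertex triangulation of the arrangement.
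2. Open and closed halfspaces cut $O(m^d)$ different subsets out of $m$ points in $\mathbb R^d$, and these subsets can be listed in polynomial time.

**Fact D ($\varepsilon$-nets [HW87]).** For a definable relation $R$, a finite set $I$ of vectors and $0<\varepsilon\le1/2$, there is a subset of $I$ of size $O(\varepsilon^{-1}\log\varepsilon^{-1})$ that meets every set $\{p\in I:R(p,q)\}$ with more than $\varepsilon|I|$ elements. (The VC-dimension is bounded by Facts A and C.)

**Fact E (Planar separators [LT79]).** The vertices of a planar graph with $\nu$ vertices and nonnegative vertex weights can be partitioned into $A_1,A_2,S$ such that no edge joins $A_1$ to $A_2$, each $A_i$ has at most $2/3$ of the total weight, and $|S|\le\sqrt{8\nu}$.

## 3 Rounding the Objects

A *rounding* of a set $U$ of objects assigns to every $u\in U$ a set $F(u)$ with $u\subseteq F(u)\subseteq\Omega$. For a center $T$ define
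$$M(T)=\{u\in U: F(u)\cap T=\emptyset\},\qquad N(T)=\{u\in U: u\cap T=\emptyset,\ F(u)\cap T\ne\emptyset\}.$$
Thus $M(T)$ consists of the objects that miss $T$ even after rounding. We call $N(T)$ the *neighborhood* of $T$. In this section we prove the following theorem.

**Theorem 1.** *There are constants $c\ge1$, $\kappa>0$ and $r_0\ge2$ with the following property. Given a nonempty set $U$ of objects and an integer $r\ge r_0$, one can compute in time polynomial in $|U|$ and $r$ a family $\mathcal D$ of at most $r^c$ subsets of $U$ such that, for some rounding of $U$:*

*(a) $M(T)\in\mathcal D$ for every center $T$.*

*(b) Let $T_0,T_1,\dots,T_j$ be centers and let $X=U\cap M(T_1)\cap\dots\cap M(T_j)$. Then $X\cap N(T_0)$ is covered by at most $c(j+1)^c$ sets $Y\in\mathcal D$, each satisfying $Y\subseteq X$ and $|Y|\le |U|/r^{\kappa}$.*

We call $\mathcal D$ the *dictionary* of $U$, and we call a member *small* if its size is at most $|U|/r^\kappa$.

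**The rounding.** Let $R(p,q)$ be the relation $[p]\cap[q]\cap\Omega\neq\emptyset$, where $p$ encodes a set of complexity at most $k$ and $q$ encodes a center. Let $\phi$, with values in $\mathbb R^d$, be given by Fact A. It maps $U$ to $|U|$ distinct points.

We partition $U$ into classes $U_i$, which we call *atoms*, and choose a cell $\Delta_i$ containing the points of $U_i$.

- If $|U|\ge2r$, apply Fact B with $s=\lceil |U|/r\rceil$. This gives at most $r$ atoms, each of size at most $4|U|/r$.
- If $|U|<2r$, each object forms its own atom, and its cell is a single point.

For a cell $\Delta$ let
$$F(\Delta)=\Omega\cap\bigcup_{p:\ \phi(p)\in\Delta}[p],$$
where $p$ ranges over all encodings, whether or not they occur in the input. For $u\in U_i$ we set $F(u)=F(\Delta_i)$. This is a rounding.

A cell $\Delta$ is *undecided* for a center $[q]$ if there are $p,p'$ with $\phi(p),\phi(p')\in\Delta$ such that $R(p,q)$ holds and $R(p',q)$ does not. An atom is undecided if its cell is.

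**Lemma 2 (Neighborhoods are small).** *For every center $T$, the atoms that are undecided for $T$ cover $N(T)$, and their total size is $O(|U|/r^{1/d})$.*

*Proof.* Let $u\in U_i\cap N(T)$. Since $F(\Delta_i)$ meets $T$, some $p$ with $\phi(p)\in\Delta_i$ is in relation with $T$. The encoding of $u$ is not. Hence $U_i$ is undecided.

If $|U|<2r$, no atom is undecided, because $\phi$ is injective. Otherwise, consider the $O(1)$ hyperplanes that Fact A associates with $T$. A cell is convex, so if none of them crosses it, all its points have the same position relative to them, and it is not undecided. By Fact B there are therefore $O(r^{1-1/d})$ undecided atoms. Each has size at most $4|U|/r$. ∎

**The dictionary.** The relations "$F(\Delta)$ meets $[q]$" and "$\Delta$ is undecided for $[q]$" are definable relations between the encoding of $\Delta$ and $q$. Applying Fact A to them gives a second map $\psi$, with values in some $\mathbb R^{d'}$, and at most $b$ hyperplanes for each center, where $b$ is a constant.

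Let $\mathcal H$ consist of the sets
$$\bigcup\{U_i:\psi(\Delta_i)\in H\},$$
where $H$ is an open or closed halfspace of $\mathbb R^{d'}$. Let $\mathcal D$ consist of all Boolean combinations, within $U$, of at most $\max\{2b,\,2d'+2\}$ members of $\mathcal H$.

*Proof of Theorem 1.* There are at most $2r$ atoms. By Fact C(2), the families $\mathcal H$ and $\mathcal D$ have size $r^{O(1)}$ and can be computed in polynomial time.

Whether $F(\Delta_i)$ meets $T$ depends only on the position of $\psi(\Delta_i)$ relative to $b$ hyperplanes, that is, on its membership in $2b$ open halfspaces. This proves (a).

For (b), take the at most $b(j+1)$ hyperplanes of $T_0,\dots,T_j$ in $\mathbb R^{d'}$. By Fact C(1), the points $\psi(\Delta_i)$ are covered by $O((j+1)^{d'})$ cells that these hyperplanes do not cross. For each such cell $C$, the set
$$Y_C=\bigcup\{U_i:\psi(\Delta_i)\in C\}$$
belongs to $\mathcal D$. Keep the sets $Y_C$ that meet $X\cap N(T_0)$. They cover $X\cap N(T_0)$.

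A kept set $Y_C$ contains an atom whose rounded shape misses $T_1,\dots,T_j$ and which, by Lemma 2, is undecided for $T_0$. Since $C$ is not crossed, all atoms of $Y_C$ have both properties. The first property gives $Y_C\subseteq X$. The second gives $|Y_C|=O(|U|/r^{1/d})$, again by Lemma 2. With $\kappa=1/(2d)$ and $r_0$ large enough, this is at most $|U|/r^\kappa$. ∎

## 4 Cutting a Region

A *$t$-region* is an open set $P\subseteq\Omega$ for which there is a set $\Sigma$ of at most $t$ pairwise disjoint trapezoids, all disjoint from $P$, whose closures cover $\partial P\cap\Omega$. We call $\Sigma$ a *fence* of $P$. A region need not be connected. The square $\Omega$ is a region with an empty fence.

Regions appear only in the analysis. In this section we prove that they can be cut at small cost.

**Theorem 3.** *There are constants $c_2$ and $t_0$ with the following property. Let $t\ge t_0$, let $P$ be a $t$-region, and let $I$ be an independent set of $m\ge t^2$ objects contained in $P$. Then there are disjoint $t$-regions $P_1,P_2\subseteq P$ and, for $i=1,2$, disjoint $t$-regions $P_{i1},P_{i2}\subseteq P_i$ such that*

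*(a) each $P_{ij}$ contains at most $2m/3$ objects of $I$, and*

*(b) all but at most $c_2m(\log t)/t$ objects of $I$ are contained in some $P_{ij}$.*

A *tiling* is a finite set of pairwise disjoint trapezoids, called *tiles*, whose closures cover $\Omega$. The first lemma is the usual vertical decomposition.

**Lemma 4 (Tilings).** *There is a constant integer $c_1\ge1$ such that, for $t\ge1$, every set of at most $t$ pairwise disjoint trapezoids is contained in a tiling with at most $c_1t$ tiles.*

*Proof.* Sweep a vertical line across $\Omega$. Maintain the vertical order of the trapezoids that it meets, with the bottom and top sides of $\Omega$ as first and last elements. The order changes only when a trapezoid starts or ends, and each such event creates at most two new consecutive pairs. So there are $O(t)$ pairs, each with an interval during which it is consecutive.

Over such an interval, the gap between the two elements is $\{(x,y):g(x)<y<f(x)\}$, where $g$ bounds the lower element from above and $f$ bounds the upper element from below. The set $\{x:g(x)<f(x)\}$ has constant complexity, so it consists of $O(1)$ open intervals. Hence the gap is a union of $O(1)$ disjoint trapezoids. Adding these for all gaps gives the tiling. ∎

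**Lemma 5 (Describing a region by centers).** *For every $t$-region $P$, $t\ge1$, there are at most $c_1t$ centers $T_1,\dots,T_j$ with $P=\Omega\setminus(T_1\cup\dots\cup T_j)$.*

*Proof.* Extend a fence $\Sigma$ to a tiling. A tile outside $\Sigma$ misses the closures of the tiles in $\Sigma$, so it misses $\partial P$. Being connected, it is either contained in $P$ or disjoint from $P$. Take as centers the closures of all tiles that are disjoint from $P$. They miss $P$ because $P$ is open.

Every $z\in\Omega\setminus P$ lies in the closure of some tile. If that tile is contained in $P$, then $z\in\partial P$, so $z$ also lies in the closure of a tile of $\Sigma$. In either case $z$ lies in one of the centers. ∎

Two tiles are *adjacent* if their closures share infinitely many points. The boundaries of the tiles form a finite plane graph in which the tiles are faces, and adjacent tiles share an edge. Hence the adjacency graph is planar. For a set $A$ of tiles, let $Q(A)$ be the open set obtained from $\Omega$ by removing the closures of all tiles not in $A$.

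**Lemma 6 (Separators split regions).** *Partition a tiling into $A_1,A_2,S$ so that no tile of $A_1$ is adjacent to a tile of $A_2$.*

*(a) Removing the closures of the tiles of $S$ from $\Omega$ leaves the disjoint union of $Q(A_1)$ and $Q(A_2)$.*

*(b) If a region $P$ has a fence $\Sigma$ contained in the tiling, then $S\cup(\Sigma\cap A_i)$ is a fence of $P\cap Q(A_i)$.*

*Proof.* (a) The sets $Q(A_1)$ and $Q(A_2)$ are disjoint, since every point of $\Omega$ lies in the closure of some tile. Let $Z_i$ be the union of the closures of the tiles of $A_i$. Then $Z_1\cap Z_2$ is finite.

Let $z\in\Omega$ avoid the closures of the tiles of $S$, and choose an open disk $D\subseteq\Omega$ around $z$ that avoids them too. The set $D\setminus(Z_1\cap Z_2)$ is connected and is partitioned by the closed sets $Z_1$ and $Z_2$. So it lies in one of them, say $Z_1$. Then $D$ meets no tile of $A_2$, and thus $z\in Q(A_1)$.

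(b) The listed tiles are pairwise disjoint and miss $P\cap Q(A_i)$. Let $z\in\Omega$ be a boundary point of $P\cap Q(A_i)$ that is not in the closure of a tile of $S$. It cannot lie in the open set $Q(A_{3-i})$, so by (a) it lies in $Q(A_i)$. Therefore $z\in\partial P$, and $z$ lies in the closure of a tile of $\Sigma$. That tile belongs to $A_i$, because $z\in Q(A_i)$. ∎

*Proof of Theorem 3.* For $u\in I$, let $u^+$ be the open $\lambda$-neighborhood of $u$. By compactness, we can choose $\lambda>0$ so that these sets are pairwise disjoint and contained in $P$.

Let $\varepsilon=c_2(\log t)/t^2$, for a constant $c_2\ge1$ fixed below. Then $\varepsilon m\ge1$. By Fact D there is a set $J\subseteq I$ of size $O(t^2/c_2)$ such that every trapezoid meeting more than $\varepsilon m$ of the sets $u^+$ meets $v^+$ for some $v\in J$.

Take a fence $\Sigma$ of $P$ and, for each $v\in J$, take $O(1)$ disjoint trapezoids whose union is a dense subset of $v^+$. All these trapezoids are pairwise disjoint. By Lemma 4 they extend to a tiling with $\nu=O(t+t^2/c_2)$ tiles. We fix first $c_2$ and then $t_0$ so large that $\nu\le t^2/288$ and $\varepsilon\le1/2$. Then $\sqrt{8\nu}\le t/6$.

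We claim that the closure of each tile meets at most $\varepsilon m$ objects of $I$. If $u$ meets the closure of a tile, then $u^+$ meets the tile itself. A tile chosen inside some $v^+$ meets only one of the sets $u^+$. Any other tile is open and misses a dense subset of each $v^+$ with $v\in J$, so it misses these sets entirely. By the choice of $J$ it meets at most $\varepsilon m$ of the sets $u^+$. This proves the claim.

We now apply Fact E twice to the adjacency graph.

- Give weight 1 to the tiles of $\Sigma$ and weight 0 to the others. Let $A_1,A_2,S$ be the resulting partition.
- Assign each object of $I$ to one tile whose closure it meets, and weight each tile by the number of objects assigned to it. Let $B_1,B_2,S'$ be the resulting partition.

Define
$$P_i=P\cap Q(A_i),\qquad P_{ij}=P_i\cap Q(B_j).$$
By Lemma 6(b), $P_i$ has a fence of at most $2t/3+t/6$ tiles. A second application shows that $P_{ij}$ has a fence of at most $2t/3+t/6+t/6=t$ tiles. The required disjointness follows from Lemma 6(a).

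An object contained in $Q(B_j)$ is assigned to a tile of $B_j$, which proves (a). At most $(t/3)\varepsilon m\le c_2m(\log t)/t$ objects meet the closure of a tile of $S\cup S'$. Every other object is connected, so by Lemma 6(a) it lies in one $Q(A_i)$ and in one $Q(B_j)$. This proves (b). ∎

## 5 Maximum Independent Set (Algorithms)

Section 5.1 treats the unweighted problem. Section 5.2 derives the results for weights and for coloring.

### 5.1 A Subpolynomial Approximation for MaxIS

**Theorem 7.** *For every fixed $k$ there is a deterministic polynomial-time algorithm that computes a $2^{O(\sqrt{\log\alpha}\,\log\log\alpha)}$-approximation for MaxIS of compact connected sets of complexity at most $k$ in the plane.*

**Parameters.** The algorithm has an integer parameter $t$ with $t_0\le t\le t_0+\lceil\log n\rceil$. We set
$$r=\max\{r_0,\lceil n^{1/t}\rceil\},\qquad \tau=c_1t.$$
Here $n$ is the size of the original input, so $r$ is the same in all recursive calls. The analysis also uses
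$$\eta=\frac{c_2\log t+1}{t},\qquad \delta=5\eta,\qquad K=4\tau t\cdot c(\tau+1)^c .$$
We enlarge $t_0$ so that $\eta\le1/10$ for all $t\ge t_0$. Note that $t^2\le K\le t^{O(1)}$.

**Algorithm.** Two sets of objects are *apart* if no object of one meets an object of the other. Phase I solves all small members of the dictionary recursively. These solutions take care of heavy neighborhoods. Phase II searches through all ways of cutting the rounded instance.

> **Algorithm 1:** $\mathrm{Solve}(U)$
>
> 1. If $U=\emptyset$, return $\emptyset$. Otherwise compute the dictionary $\mathcal D$ of $U$ by Theorem 1.
>
> *Phase I*
>
> 2. For every nonempty small $Y\in\mathcal D$, compute $\mathrm{Solve}(Y)$.
>
> *Phase II*
>
> 3. Let $\mathcal F$ consist of $U$ and all intersections of at most $\tau$ members of $\mathcal D$.
> 4. For each $X\in\mathcal F$, in order of nondecreasing size, let $\mathrm{best}(X)$ be a largest set among
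>    - (i) the subsets of $X$ with at most one element,
>    - (ii) the sets $\mathrm{Solve}(Y)$ from Phase I with $Y\subseteq X$,
>    - (iii) the sets $\mathrm{best}(X_1)\cup\mathrm{best}(X_2)$, where $X_1,X_2\in\mathcal F$ are nonempty subsets of $X$ that are apart.
> 5. Return $\mathrm{best}(U)$.

In (iii), the sets $X_1$ and $X_2$ are disjoint and nonempty. Both are therefore smaller than $X$, and their entries are already known.

**Lemma 8 (Valid solutions).** *Each $\mathrm{best}(X)$ is an independent subset of $X$. If $X,X_1,X_2\in\mathcal F$ and $X_1,X_2\subseteq X$ are apart, then*
$$|\mathrm{best}(X)|\ge|\mathrm{best}(X_1)|+|\mathrm{best}(X_2)|.$$

*Proof.* The first statement follows by induction on $|U|$ and then on $|X|$, since each of (i)–(iii) yields an independent subset of $X$. If $X_1$ and $X_2$ are nonempty, the inequality follows from (iii). If, say, $X_2$ is empty, it holds because every candidate for $\mathrm{best}(X_1)$ is also a candidate for $\mathrm{best}(X)$. ∎

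**Lemma 9 (Large solutions).** *Let $h\ge0$ be an integer. If $|U|<r^{\kappa h}$, then*
$$|\mathrm{Solve}(U)|\ge\alpha(U)^{1-\delta}/K^h .$$

*Proof.* We use induction on $h$. The statement is trivial for $U=\emptyset$, which covers $h=0$. Let $h\ge1$ and $U\neq\emptyset$, and let $F$ be the rounding that belongs to the dictionary of $U$. For a $t$-region $P$ define
$$X_P=\{u\in U:F(u)\subseteq P\}.$$
If $T_1,\dots,T_j$ are the centers that describe $P$ in Lemma 5, then $j\le\tau$ and
$$X_P=U\cap M(T_1)\cap\dots\cap M(T_j). \tag{1}$$
By Theorem 1(a), $X_P\in\mathcal F$. Moreover, $P'\subseteq P$ implies $X_{P'}\subseteq X_P$, and disjoint regions give sets that are apart. Since $X_\Omega=U$, it suffices to prove the following.

**Claim.** *For every $t$-region $P$ and every independent set $I\subseteq X_P$, we have $|\mathrm{best}(X_P)|\ge|I|^{1-\delta}/K^h$.*

We prove the claim by induction on $m=|I|$. It is trivial for $m=0$. If $1\le m<t^2$, option (i) suffices because $K\ge t^2$.

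Let $m\ge t^2$. The objects of $I$ lie in $P$, so Theorem 3 gives regions $P_i$ and $P_{ij}$. Describe each of the four regions $P_{ij}$ by Lemma 5, and let $\mathcal T$ be the resulting set of at most $4\tau$ centers. Call $T\in\mathcal T$ *heavy* if
$$|N(T)\cap I|>\frac{m}{4\tau t}.$$

*Case 1: some center $T_0\in\mathcal T$ is heavy.* By (1) and Theorem 1(b), the set $N(T_0)\cap I$ is covered by at most $c(\tau+1)^c$ small members of $\mathcal D$, all contained in $X_P$. One of them, $Y$, contains at least $m/K$ objects of $I$. It satisfies $|Y|\le|U|/r^\kappa<r^{\kappa(h-1)}$. By option (ii) and the induction on $h$,
$$|\mathrm{best}(X_P)|\ \ge\ |\mathrm{Solve}(Y)|\ \ge\ \frac{(m/K)^{1-\delta}}{K^{h-1}}\ \ge\ \frac{m^{1-\delta}}{K^h}.$$

*Case 2: no center in $\mathcal T$ is heavy.* Then at most $m/t$ objects of $I$ lie in the neighborhood of some center in $\mathcal T$. Consider an object $u\in I$ that is contained in $P_{ij}$ and lies in none of these neighborhoods. It misses the centers that describe $P_{ij}$, so $F(u)$ misses them too. Thus $u\in X_{P_{ij}}$.

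Let $m_{ij}=|I\cap X_{P_{ij}}|$. Theorem 3 now gives
$$m_{ij}\le\frac{2m}{3},\qquad\sum_{i,j}m_{ij}\ge(1-\eta)m .$$
We apply Lemma 8 to $X_P$, $X_{P_1}$ and $X_{P_2}$, and then use the induction on $m$:
$$|\mathrm{best}(X_P)|\ \ge\ \sum_{i,j}\frac{m_{ij}^{1-\delta}}{K^h}\ \ge\ \frac{(1-\eta)m}{(2m/3)^{\delta}K^h}\ =\ (1-\eta)\Big(\frac32\Big)^{\delta}\,\frac{m^{1-\delta}}{K^h}.$$
Since $5\ln(3/2)>2$, we have $(3/2)^{\delta}\ge1+2\eta$. Also $(1-\eta)(1+2\eta)\ge1$, because $\eta\le1/2$. This proves the claim and the lemma. ∎

*Proof of Theorem 7.* We run Algorithm 1 on the input for every $t$ with $t_0\le t\le t_0+\lceil\log n\rceil$, and return the largest solution.

**Correctness:** The output is independent by Lemma 8.

**Runtime:** Fix $t$. A call at recursion depth $i$ has a nonempty input of size at most $n/r^{\kappa i}$, so $r^i\le n^{1/\kappa}$. Each call makes at most $r^c$ further calls. Hence there are at most $r^{ci}\le n^{c/\kappa}$ calls at depth $i$, and the depth is $O(\log n)$.

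Since $t=O(\log n)$, we have $r^t\le(2r_0)^t\,n=n^{O(1)}$. Therefore, in every call,
$$|\mathcal F|\le(r^c+1)^{c_1t}=n^{O(1)},$$
with an exponent that does not depend on $t$. Whether two objects meet can be decided in constant time by quantifier elimination. So each call, excluding its recursive calls, takes polynomial time.

**Approximation Factor:** If the optimum is less than 4, a single object suffices. Otherwise let $h=\lfloor t/\kappa\rfloor+1$. Then $r^{\kappa h}>r^t\ge n$. By Lemma 9, the run with parameter $t$ has approximation factor at most
$$\alpha^{\delta}K^h=2^{O\left(\frac{\log t}{t}\log\alpha\;+\;t\log t\right)} .$$
One of the runs has $t=t_0+\lceil\sqrt{\log\alpha}\,\rceil$, for which this is $2^{O(\sqrt{\log\alpha}\,\log\log\alpha)}$. ∎

### 5.2 Weights and Coloring

Let $\rho(\alpha)=2^{C\sqrt{\log\alpha}\log\log\alpha}$, for a suitable constant $C$, bound the factor in Theorem 7. This function is increasing for $\alpha\ge4$.

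**Theorem 10.** *For every fixed $k$ there is a deterministic polynomial-time $2^{O(\sqrt{\log\alpha}\,\log\log\alpha)}$-approximation for the maximum weight independent set of objects with positive weights.*

*Proof.* Let $w$ be the largest weight and let $OPT\ge w$ be the optimal value. For $i=0,\dots,\lceil\log 2n\rceil$, run the algorithm of Theorem 7 on the class of objects with weights in $(w/2^{i+1},w/2^i]$. Return the heaviest solution.

An optimal solution has $a\le\min\{\alpha,n\}$ objects. Those of weight at most $w/(2a)$ contribute at most $OPT/2$. The others lie in $O(\log\alpha)$ of the classes, so one class contains an independent set of weight $\Omega(OPT/\log\alpha)$. On this class the algorithm finds at least a $1/\rho(\alpha)$ fraction as many objects, and weights within the class differ by a factor of at most 2. The approximation factor is thus $O(\rho(\alpha)\log\alpha)$, which is of the stated form. ∎

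**Corollary 11.** *For every fixed $k$ there is a deterministic polynomial-time algorithm that partitions $n\ge4$ objects into at most $2^{O(\sqrt{\log n}\,\log\log n)}\chi$ independent sets, where $\chi$ is the least possible number.*

*Proof.* Repeatedly apply Theorem 7 and remove the independent set found. Every set $U$ of remaining objects has $\alpha(U)\ge|U|/\chi$, so each step removes at least a $1/(\chi\rho(n))$ fraction of it. After at most $\chi\rho(n)\ln n+1$ steps, no object remains. ∎
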